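\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\m}{\mathbf m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}

\begin{document}

\title[Bilinear forms with Kloosterman sums]{Cross-ratio sums, a fourth moment on $PGL(2)$ and bilinear forms with Kloosterman sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bilinear forms with Kloosterman sums modulo $c$, with both variables of length $\sqrt c$, admit a saving of $c^{-1/16+\ep}$ over the trivial bound when $c$ is prime or, more generally, squarefree. For arbitrary $c$ and initial intervals we save $c^{-1/20+\ep}$. The previous exponent was $1/32$ in each case. The main step is a bound for the fourth moment of certain matrix coefficients of $PGL(2,\Z/c\Z)$. As an application, we count points of sumsets on a modular hyperbola.
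\end{abstract}

\maketitle

\section{Introduction}

Let $c$ be a positive integer and put $e_c(x)=e^{2\pi ix/c}$. The Kloosterman sum
\[
S(m,n;c)=\sum_{x\in(\Z/c\Z)^*}e_c(mx+n\bar x)
\]
satisfies Weil's bound $S(m,n;c)\ll c^{1/2+\ep}$ when $(m,n,c)=1$. Here and below, $\ep>0$ is arbitrarily small and need not be the same in different formulas, and implied constants depend at most on $\ep$.

Let $a$ be coprime to $c$. Let $I,J$ be intervals of length at most $N$, that is, sets of at most $N$ consecutive integers, where $N$ is a positive integer. For complex sequences $(\alpha_m)_{m\in I}$ and $(\beta_n)_{n\in J}$ consider the bilinear form
\[
\cB=\mathop{\sum_{m\in I}\sum_{n\in J}}_{(m,n,c)=1}\alpha_m\beta_nS(am,n;c).
\]
We write $\cB^*$ for the same sum restricted to $(mn,c)=1$. In terms of the $\ell^2$ norms of the sequences, Weil's bound and Parseval's identity give respectively
\begin{equation}\label{trivial}
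\cB,\ \cB^*\ll\|\alpha\|\|\beta\|Nc^{1/2+\ep}
\quad\mbox{and}\quad
\cB,\ \cB^*\ll\|\alpha\|\|\beta\|(c+N)c^{\ep}.
\end{equation}
In the P\'olya--Vinogradov range $N\asymp\sqrt c$, both bounds are $\|\alpha\|\|\beta\|c^{1+\ep}$. This range is the critical one for the second moment of twisted modular $L$-functions (see \cite{BM,BFKMM}), and one is led to the following question: for which $\delta>0$ does the bound
\begin{equation}\label{question}
\cB\ll\|\alpha\|\|\beta\|c^{1-\delta+\ep}\qquad(N\le\sqrt c)
\end{equation}
hold?

For prime moduli, Kowalski, Michel and Sawin \cite{KMS1} obtained $\delta=1/64$ by means of $\ell$-adic cohomology. Moduli with a convenient factorization had been treated by Blomer and Mili\'cevi\'c \cite{BM}. The first results for all moduli are due to Pascadi \cite{Pa} ($\delta=1/700$) and to Mili\'cevi\'c, Qin and Wu \cite{MQW} ($\delta=1/100$), both for initial intervals. The best exponent in the literature, for primes as well as for general $c$, is $\delta=1/32$, due to Blomer and Pascadi \cite{BP}.

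\subsection{Bounds for the bilinear form}
Our main theorem doubles this exponent for squarefree moduli and improves it for general moduli.

\begin{theorem}\label{main}
\begin{enumerate}
\item Suppose $c$ is squarefree and $N\le c$. Then
\begin{equation}\label{sqfree}
\cB\ll\|\alpha\|\|\beta\|c^{\ep}\left(c^{5/6}N^{5/24}+c^{17/24}N^{11/24}\right).
\end{equation}
In particular, for $N\le\sqrt c$,
\[
\cB\ll\|\alpha\|\|\beta\|c^{1-1/16+\ep}.
\]
\item Suppose $c$ is arbitrary and $I,J\subset[1,\sqrt c]$. Then
\[
\cB\ll\|\alpha\|\|\beta\|c^{1-1/20+\ep}.
\]
\end{enumerate}
\end{theorem}

Both parts rest on the next estimate, which keeps track of the squarefree part of the modulus.

\begin{theorem}\label{main2}
Let $c=qr$ with $q$ squarefree and $(q,r)=1$, and let $N\le q^{2/3}$. Then
\[
\cB^*\ll\|\alpha\|\|\beta\|\,c^{3/4+\ep}N^{3/8}
\left(1+\frac c{N^2}\right)^{1/12}\left(1+\frac{N^2}q\right)^{1/24}.
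\]
In particular, if $r\le c^{1/4}$ and $I,J$ have length at most $\sqrt c$, then
\begin{equation}\label{nearsqfree}
\cB^*\ll\|\alpha\|\|\beta\|c^{1-1/16+\ep}r^{1/24}.
\end{equation}
\end{theorem}

\noindent\textbf{Remarks}

\noindent 1. The bound \eqref{sqfree} improves on \eqref{trivial} for $c^{8/19+\ep}<N<c^{7/11-\ep}$. The corresponding range in \cite[Theorem 1.1]{BP}, which applies to all moduli, is $c^{13/28+\ep}<N<c^{7/12-\ep}$. For prime $c$, some saving is known in the wider range $c^{3/8+\ep}<N<c^{1-\ep}$ (see \cite{KMS2,Sh}).

\noindent 2. Larger savings are known for moduli of special shape. For example, \cite{Pa} gives $\delta=1/12$ when $c$ is a product of two primes of the same size.

\noindent 3. The proofs of Theorem \ref{main2} and of part (1) of Theorem \ref{main} are elementary and self-contained; they do not use even Weil's bound. In part (2), moduli with a large squarefull part are handled by two results from \cite{MQW,Pa}, which are stated in \S\ref{sec:moduli}.

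\subsection{Fourth moments of matrix coefficients}\label{sec:intro4}
Put $R=\Z/c\Z$. The group $G=PGL(2,R)$ acts on the projective line $X=\PP^1(R)$, and we regard $R$ as a subset of $X$ through $x\mapsto(x:1)$. We give $X$ the counting measure, so that $(gf)(x)=f(g^{-1}x)$ is a unitary representation of $G$ on $L^2(X)$.

\begin{definition}
For $m\in R^*$, let $\psi_m\in L^2(X)$ be equal to $c^{-1/2}e_c(mx)$ at $x\in R$, and to zero outside $R$. For an interval $I$, let $V(I)$ be the span of the $\psi_m$ with $m\in I$ and $(m,c)=1$.
\end{definition}

The form $\cB^*/c$ is a single value of a matrix coefficient $g\mapsto\la gu,v\ra$ with $u\in V(I)$ and $v\in V(-J)$; see \S\ref{sec:line}. The new input of this paper is a bound for such a function on average over the whole group.

\begin{theorem}\label{fourth}
Let $c,q,N$ be as in Theorem \ref{main2}, and let $I,J$ be intervals of length at most $N$. Then for unit vectors $u\in V(I)$ and $v\in V(J)$,
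\[
\sum_{g\in G}|\la gu,v\ra|^4\ll c^{1+\ep}N^{1/2}\left(1+\frac{N^2}q\right)^{1/2}.
\]
\end{theorem}

\subsection{Application to modular hyperbolas}
Points of sumsets on the hyperbola $xy=a$ were studied by Shkredov \cite{Sh}. When one summand is an interval, Theorem \ref{main} gives the following asymptotic formula.

\begin{corollary}\label{hyperbola}
Let $p$ be a prime, $a\in\F_p^*$ and $E_1,E_2\subset\F_p$. Let $H$ be an integer with $\sqrt p\le H\le p$. The number of solutions of
\[
(x_1+h_1)(x_2+h_2)=a,\qquad x_i\in E_i,\quad 1\le h_i\le H,
\]
is
\[
\frac{|E_1||E_2|H^2}p+O\left((|E_1||E_2|)^{1/2}H^2p^{-1/16+\ep}\right).
\]
\end{corollary}

\subsection{Limits of the method}
The best exponent one can expect in \eqref{question} is $\delta=1/4$, and we do not reach it. For a prime $p$ and $N\asymp\sqrt p$, the bound in Theorem \ref{fourth} is $p^{5/4+\ep}$, while the Schur orthogonality relations show that the sum is $\gg p$. If the upper bound $p^{1+\ep}$ were available, the argument of \S\ref{sec:words} would give $\delta=1/12$.

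\subsection{Ideas of the proofs and plan of the paper}
The description of the Kloosterman matrix through the action on the projective line is taken from Shkredov \cite{Sh} and Pascadi \cite{Pa}, and is recalled in \S\ref{sec:line}. In \cite{Pa} and \cite{BP} the largest singular value is bounded by the trace of a power of the matrix. We work instead with the singular vectors. Let $\eta$ be the largest singular value of the normalized matrix, with singular vectors $u,v$. Then $\la gu,v\ra$ has size at least about $\eta^3$ on average over a set of about $(c/N)^4$ elements of $G$. For $c=p$ and $N\asymp\sqrt p$, Theorem \ref{fourth} therefore gives $p^2\eta^{12}\ll p^{5/4+\ep}$, which is the exponent $1/16$.

The fourth moment is controlled by the $G$-invariant part of $u\otimes u\otimes\bar u\otimes\bar u$, which is essentially a function of the cross-ratio. In \S\ref{sec:cross} we evaluate this function for a product of four additive characters. It is the Legendre symbol of a quadratic polynomial, and such symbols satisfy a sharp $L^4$ inequality. The polynomial depends on the four frequencies only up to a common factor, and quadruples from a short interval are seldom proportional modulo $q$. These facts give Theorem \ref{fourth} in \S\ref{sec:fourth}. Theorems \ref{main2} and \ref{main} are deduced in \S\ref{sec:words} and \S\ref{sec:moduli}, and Corollary \ref{hyperbola} in \S\ref{sec:hyp}.

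Two ingredients have close precedents. The count of coincidences among words in Lemma \ref{words} is a version of those in \cite{Sh} and \cite{Pa}. Lemma \ref{legendre} is a homogeneous variant of the $L^2\to L^4$ extension estimate for the cone due to Mockenhaupt and Tao \cite{MT}. Legendre symbols of quadratic polynomials, and their fourth moment, are also central in \cite{BP}, where they arise in a different way, as values of the Steinberg character.

\section{Kloosterman sums and the projective line}\label{sec:line}

\subsection{Translations}
The functions $\psi_m$, $m\in R^*$, are orthonormal, and $\overline{\psi_m}=\psi_{-m}$. For $h\in R$ let $T^h=\bigl(\begin{smallmatrix}1&h\\0&1\end{smallmatrix}\bigr)$. Then $T^h\psi_m=e_c(-mh)\psi_m$.

\begin{lemma}\label{projection}
Let $I$ be an interval of length at most $c$. The orthogonal projection of $L^2(X)$ onto $V(I)$ is
\[
P_I=\sum_{h\in R}\nu_I(h)T^h,\qquad\mbox{where}\quad
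\nu_I(h)=\frac1c\sum_{\substack{m\in I\\(m,c)=1}}e_c(mh).
\]
\end{lemma}

\begin{proof}
Let $m\in R^*$. The operator $c^{-1}\sum_he_c(mh)T^h$ is the orthogonal projection onto the space of $f$ with $T^hf=e_c(-mh)f$ for all $h$. A point $(x:y)$ outside $R$ has $p\mid y$ for some prime $p\mid c$, so it is fixed by $T^{c/p}$. Since $e_c(-mc/p)\ne1$, such an $f$ vanishes at this point. On $R$ it is determined by $f(0)$. Hence the space is $\C\psi_m$, and we sum over $m$.
\end{proof}

\subsection{The Weyl element}
Let $w=\bigl(\begin{smallmatrix}0&a\\1&0\end{smallmatrix}\bigr)$. Its square is trivial in $G$, so it acts on $L^2(X)$ as a self-adjoint operator. For $x\in R$, the point $wx=(a:x)$ lies in $R$ exactly when $x$ is a unit. Therefore
\[
\la w\psi_m,\psi_{-n}\ra=\frac1cS(am,n;c)\qquad(m,n\in R^*).
\]
For $N\le c$ it follows that
\begin{equation}\label{operator}
|\cB^*|\le c\,\|\alpha\|\|\beta\|\,\|P_{-J}\,w\,P_I\|.
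\end{equation}

\section{Cross-ratio sums}\label{sec:cross}

Let $\Pi$ be the orthogonal projection of $L^2(X^4)$ onto the functions invariant under the diagonal action of $G$. For $\m=(m_1,m_2,m_3,m_4)\in(R^*)^4$ put
\[
\Psi_\m=\psi_{m_1}\otimes\psi_{m_2}\otimes\psi_{m_3}\otimes\psi_{m_4},
\qquad k_c(\m)=|G|^{1/2}\,\Pi\Psi_\m .
\]
Applying $T^1$ shows that $k_c(\m)=0$ unless $\m$ belongs to
\[
\mathcal M_c=\{\m\in(R^*)^4:\ m_1+m_2+m_3+m_4=0\}.
\]
Applying a diagonal matrix shows that
\begin{equation}\label{scaling}
k_c(\lambda\m)=k_c(\m)\qquad(\lambda\in R^*).
\end{equation}
By the Chinese remainder theorem and \eqref{scaling},
\begin{equation}\label{crt}
k_{c_1c_2}(\m)=k_{c_1}(\m)\otimes k_{c_2}(\m)\qquad\mbox{if }(c_1,c_2)=1.
\end{equation}

\begin{definition}
A \emph{class} modulo $c$ is an orbit of $R^*$ on $\mathcal M_c$. An element $\m\in\mathcal M_c$, or its class, is \emph{generic} if $m_1+m_2$, $m_1+m_3$ and $m_1+m_4$ are units.
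\end{definition}

\subsection{A bound for every modulus}

\begin{proposition}\label{size}
For all $c$ and all $\m\in\mathcal M_c$, we have $\|k_c(\m)\|^2\ll c^{1+\ep}$.
\end{proposition}

\begin{proof}
By \eqref{crt}, it suffices to prove $\|k_c(\m)\|^2\ll(l+1)^3c$ for $c=p^l$, with an absolute constant. We have
\[
\|k_c(\m)\|^2=\sum_{g\in G}\la g\Psi_\m,\Psi_\m\ra
=c^{-4}\sum_{g\in G}\ \sum_{\substack{x\in R^4\\ gx\in R^4}}e_c(\m\cdot x-\m\cdot gx).
\]
Put $s=x_4$, $s'=gx_4$ and $y_i=x_i-s$ for $i\le3$. Then $g=T^{s'}\bigl(\begin{smallmatrix}b&0\\t&1\end{smallmatrix}\bigr)T^{-s}$ with unique $b\in R^*$ and $t\in R$. The condition $gx\in R^4$ says that every $1+ty_i$ is a unit, and we assume this of all pairs $(y,t)$ below. The phase equals $L-bF$, where
\[
L=\sum_{i\le3}m_iy_i,\qquad F=\sum_{i\le3}\frac{m_iy_i}{1+ty_i}.
\]
Sum over $s,s',b$, and average over the substitutions $(y,t)\mapsto(\lambda y,t/\lambda)$ with $\lambda\in R^*$, which multiply $L$ and $F$ by $\lambda$. This gives
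\[
\|k_c(\m)\|^2=\frac1{c^2\varphi(c)}\sum_{y,t}S(L,0;c)\,S(F,0;c).
\]
The Ramanujan sum $S(z,0;c)$ is bounded in absolute value by the sum of those $d\in\{c,c/p\}$ that divide $z$. So it is enough to show, for $d,d'\mid c$, that
\begin{equation}\label{count}
\#\{(y,t):\ d\mid L,\ d'\mid F\}\ll(l+1)^3\frac{c^4}{dd'}.
\end{equation}

The involution $(y_i,t)\mapsto(y_i/(1+ty_i),-t)$ exchanges $L$ and $F$, so we may assume that $d'\mid d$. With $U(y)=\sum_{i\le3}m_iy_i^2$ we have the identity
\[
F\prod_{i\le3}(1+ty_i)=\bigl(1+t(y_1+y_2+y_3)\bigr)L-t\bigl(U(y)+tm_4y_1y_2y_3\bigr).
\]
Hence the pairs in \eqref{count} satisfy
\[
t\bigl(U(y)+tm_4y_1y_2y_3\bigr)\equiv0\pmod{d'}.
\]
Fix $y$ and $d_0=(t,d')$. Then $t/d_0$ satisfies a linear congruence modulo $d'/d_0$ with constant term $U(y)$. If this is soluble, its number of solutions divides $(U(y),d')$. Thus each $y$ allows at most $(l+1)(U(y),d')\,c/d'$ values of $t\in R$.

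Given $y_1,y_2$, there are $c/d$ values of $y_3$ with $d\mid L$. For these, $m_3U(y)$ is congruent modulo $d$ to
\[
U_0(y_1,y_2)=m_1(m_1+m_3)y_1^2+2m_1m_2y_1y_2+m_2(m_2+m_3)y_2^2.
\]
The discriminant of this form is $4m_1m_2m_3m_4$, which is four times a unit. At a root of $U_0(x,1)$ or of $U_0(1,x)$ modulo $p$, the derivative is therefore twice a unit. By Hensel's lemma, these polynomials have $O(1)$ roots modulo $p^j$ for every $j\le l$, also when $p=2$.

Consider the pairs $(y_1,y_2)$ with $p^j\mid U_0(y_1,y_2)$. For $i<j/2$, those divisible by $p^i$ but not by $p^{i+1}$ make up a proportion $O(p^{-2i}p^{-(j-2i)})$ of $R^2$. Those divisible by $p^{\lceil j/2\rceil}$ make up a proportion at most $p^{-j}$. Summing over $i$ and $j$, we get
\[
\sum_{y_1,y_2\in R}(U_0(y_1,y_2),d')\ll(l+1)^2c^2,
\]
and \eqref{count} follows.
\end{proof}

\subsection{Evaluation at a prime}
Let $c=p$ be an odd prime and let $\chi$ be the Legendre symbol. The group $G$ is sharply $3$-transitive on $X$. Its orbits on $X^4$ are thus the orbits $O_\lambda$ of $(0,1,\lambda,\infty)$ for $\lambda\in\F_p\setminus\{0,1\}$, each of size $|G|$, together with one orbit for each of the $14$ partitions of $\{1,2,3,4\}$ into at most three blocks. The functions $\phi_O=|O|^{-1/2}1_O$ form an orthonormal basis of the invariant functions.

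\begin{proposition}\label{evaluation}
Let $\m\in\mathcal M_p$ be generic, and put
\[
Q_\m(\lambda)=\bigl((m_1+m_2)\lambda+m_1+m_3\bigr)^2+4m_1m_4\lambda .
\]
Then
\[
\la k_p(\m),\phi_{O_\lambda}\ra=\chi(Q_\m(\lambda))+\frac3p\qquad(\lambda\ne0,1),
\]
and $\la k_p(\m),\phi_O\ra\ll1$ for the remaining $14$ orbits $O$.
\end{proposition}

\begin{proof}
For any orbit $O$,
\begin{equation}\label{coordinate}
\la k_p(\m),\phi_O\ra=\left(\frac{|G|}{|O|}\right)^{1/2}\frac1{p^2}\sum_{x\in O\cap\F_p^4}e_p(\m\cdot x).
\end{equation}
Suppose first that $O$ comes from a partition. As $\m$ is generic, no non-empty proper subsum of $m_1+\dots+m_4$ vanishes. Remove the condition that different blocks carry different values by inclusion and exclusion. Only the terms with all $x_i$ equal survive, so the sum in \eqref{coordinate} is $O(p)$. Since $|G|/|O|\le p^2$, the second assertion follows.

The elements of $G$ that map $0,1,\lambda,\infty$ into $\F_p$ are the maps $x\mapsto s+b/(x-\theta)$ with $s\in\F_p$, $b\in\F_p^*$ and $\theta\in\F_p\setminus\{0,1,\lambda\}$. For $O=O_\lambda$, the sum in \eqref{coordinate} is therefore
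\[
p\sum_{\theta\ne0,1,\lambda}\ \sum_{b\ne0}
e_p\left(b\Bigl(\frac{m_1}{-\theta}+\frac{m_2}{1-\theta}+\frac{m_3}{\lambda-\theta}\Bigr)\right)
=p\bigl(pn-(p-3)\bigr),
\]
where $n$ is the number of roots $\theta\in\F_p\setminus\{0,1,\lambda\}$ of
\[
m_1(\theta-1)(\theta-\lambda)+m_2\theta(\theta-\lambda)+m_3\theta(\theta-1).
\]
This polynomial does not vanish at $0$, $1$ or $\lambda$. Its leading coefficient is $-m_4\ne0$ and its discriminant is $Q_\m(\lambda)$. Hence $n=1+\chi(Q_\m(\lambda))$, which gives the first assertion.
\end{proof}

\subsection{An $L^4$ inequality}

\begin{lemma}\label{legendre}
Let $p$ be an odd prime. For any complex numbers $(z_t)_{t\in\F_p}$,
\[
\sum_Q\Bigl|\sum_{t\in\F_p}z_t\chi(Q(t))\Bigr|^4\ll p^2\|z\|^4,
\]
where $Q$ runs over the monic quadratic polynomials over $\F_p$ with non-zero discriminant.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the set of polynomials $\kappa_2t^2+\kappa_1t+\kappa_0$ with $\kappa_1^2\ne4\kappa_0\kappa_2$. It contains the $p-1$ non-zero multiples of each $Q$ in the statement. So it suffices to bound the corresponding sum over $\mathcal D$ by $O(p^3\|z\|^4)$. On expanding the fourth power, we meet the sums
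\[
\Sigma(t_1,\dots,t_4)=\sum_{Q\in\mathcal D}\chi\bigl(Q(t_1)Q(t_2)Q(t_3)Q(t_4)\bigr).
\]
Let $\Sigma_0$ be the same sum over all polynomials of degree at most two, and let $j$ be the number of distinct $t_i$. The non-zero polynomials outside $\mathcal D$ are the constants $\kappa$ and the polynomials $\kappa(t-\theta)^2$. Hence
\[
\Sigma=\Sigma_0-(p-1)(p+1-j).
\]

Suppose $j=4$, and put $D_i=\prod_{i'\ne i}(t_i-t_{i'})$. By Lagrange interpolation, the values $y_i=Q(t_i)/D_i$ run once over the solutions of $y_1+\dots+y_4=0$. The product $D_1D_2D_3D_4$ is a square, and the fourth power of a quadratic Gauss sum is $p^2$. Therefore
\[
\Sigma_0=\frac1p\sum_{h\ne0}\Bigl(\sum_y\chi(y)e_p(hy)\Bigr)^4=p(p-1),
\]
and so $\Sigma=3(p-1)$.

Suppose $j\le3$. The values of $Q$ at the distinct points are then independent and uniformly distributed. If some point occurs an odd number of times, we get $\Sigma_0=0$ and $\Sigma\ll p^2$. Otherwise the $t_i$ are equal in pairs, and we use $|\Sigma|\le p^3$.

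Altogether, the sum over $\mathcal D$ is
\[
\ll p\|z\|_1^4+p^2\|z\|_1^2\|z\|^2+p^3\|z\|^4 .
\]
Since $\|z\|_1^2\le p\|z\|^2$, this proves the lemma.
\end{proof}

We shall need the dual inequality, with vector coefficients and a composite modulus.

\begin{proposition}\label{restriction}
Let $q$ be squarefree, and let $\m$ run over representatives of the generic classes modulo $q$. For any vectors $\zeta_\m$ in a finite-dimensional Hilbert space $\mathcal H$,
\[
\Bigl\|\sum_\m k_q(\m)\otimes\zeta_\m\Bigr\|\ll q^{1/2+\ep}\Bigl(\sum_\m\|\zeta_\m\|^{4/3}\Bigr)^{3/4}.
\]
\end{proposition}

\begin{proof}
First let $q=p$ be prime. There are no generic classes modulo $2$, so assume that $p$ is odd. Choose the representatives with $m_1+m_2=1$; there are at most $p^2$ of them. Then $Q_\m$ is monic, and direct calculation gives
\[
\operatorname{disc}Q_\m=16m_1m_2m_3m_4\ne0,\quad
Q_\m(0)=(m_1+m_3)^2,\quad Q_\m(1)=(m_1+m_4)^2 .
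\]
The three sums $m_1+m_i$, $i=2,3,4$, add up to $2m_1$, so they determine $\m$. Thus the map $\m\mapsto Q_\m$ is at most four-to-one.

By Proposition \ref{evaluation}, every $Z\in L^2(X^4)$ satisfies
\[
\la Z,k_p(\m)\ra=\sum_{\lambda\ne0,1}\la Z,\phi_{O_\lambda}\ra\chi(Q_\m(\lambda))+O(\|Z\|).
\]
Lemma \ref{legendre} now gives $\sum_\m|\la Z,k_p(\m)\ra|^4\ll p^2\|Z\|^4$.

Next let $Z\in L^2(X^4)\otimes\mathcal H$ have components $Z_j$ with respect to an orthonormal basis of $\mathcal H$, and put $Z(\m)^2=\sum_j|\la Z_j,k_p(\m)\ra|^2$ with $Z(\m)\geq 0$. By Minkowski's inequality, $\sum_\m Z(\m)^4\ll p^2\|Z\|^4$. By H\"older's inequality,
\[
\Bigl|\Bigl\la Z,\sum_\m k_p(\m)\otimes\zeta_\m\Bigr\ra\Bigr|
\le\sum_\m Z(\m)\|\zeta_\m\|
\le C_0p^{1/2}\|Z\|\Bigl(\sum_\m\|\zeta_\m\|^{4/3}\Bigr)^{3/4},
\]
with $C_0$ absolute. This proves the proposition for primes.

In general, a generic class modulo $q$ is a choice of a generic class modulo each $p\mid q$. By \eqref{crt} we may apply the prime case to one prime at a time, including the other tensor factors in $\mathcal H$. The resulting constant is $\prod_{p\mid q}C_0p^{1/2}\ll q^{1/2+\ep}$.
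\end{proof}

\section{The fourth moment: Proof of Theorem \ref{fourth}}\label{sec:fourth}

\subsection{Reduction to additive quadruples}
Put $Y=1+N^2/q$. For $u\in L^2(X)$ let
\[
\Xi(u)=|G|^{1/2}\,\Pi(u\otimes u\otimes\bar u\otimes\bar u).
\]
The action of $G$ commutes with complex conjugation, so
\[
\sum_{g\in G}|\la gu,v\ra|^4=\la\Xi(u),\Xi(v)\ra\le\|\Xi(u)\|\,\|\Xi(v)\|.
\]
It is therefore enough to prove
\begin{equation}\label{goal}
\|\Xi(u)\|\ll c^{1/2+\ep}(NY)^{1/4}
\end{equation}
for $u=\sum\alpha_m\psi_m$ with $\|\alpha\|=1$, where $m$ runs over the elements of $I$ coprime to $c$.

As $N\le c^{2/3}$, we have $2(N-1)<c$. Hence a congruence $m_1+m_2\equiv m_3+m_4\pmod c$ between elements of $I$ is an equality. Let $\cQ_0$ be the set of $\m=(m_1,m_2,-m_3,-m_4)$ with $m_i\in I$ coprime to $c$ and $m_1+m_2=m_3+m_4$. For $\m\in\cQ_0$ write
\[
A=m_1+m_2,\quad B=m_1-m_3,\quad C=m_1-m_4,\quad
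\omega_\m=\alpha_{m_1}\alpha_{m_2}\overline{\alpha_{m_3}\alpha_{m_4}}.
\]
The integers $A,B,C$ determine $\m$. For $\cQ\subset\cQ_0$ put $\Xi_\cQ=\sum_{\m\in\cQ}\omega_\m k_c(\m)$, so that $\Xi(u)=\Xi_{\cQ_0}$.

We call $\sum_{\m\in\cQ}|\omega_\m|$ the \emph{mass} of $\cQ$. By Proposition \ref{size}, a set of mass $O(1)$ has $\|\Xi_\cQ\|\ll c^{1/2+\ep}$, which is acceptable in \eqref{goal}. This applies to the quadruples with $BC=0$, whose mass is at most $2$.

Partition the other quadruples according to the values of
\[
d_1=(B,q),\qquad d_2=(C,q/d_1),\qquad d_3=(A,q/(d_1d_2)),
\]
and write $q=d_1d_2d_3q'$. There are $O(c^\ep)$ parts. So it suffices to bound $\|\Xi_\cQ\|$ by the right side of \eqref{goal} for any set $\cQ$ on which
\begin{equation}\label{conditions}
d_1\mid B,\quad d_2\mid C,\quad d_3\mid A,\quad(ABC,q')=1,\quad BC\ne0 .
\end{equation}

If $d_3>N$, then $A$ takes at most two values on $\cQ$. Each contributes mass at most $(\sum_m|\alpha_m\alpha_{A-m}|)^2\le1$.

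If $d_1d_2>N$, then the congruences $m_1\equiv m_3$, $m_2\equiv m_4\pmod{d_1}$ and $m_1\equiv m_4$, $m_2\equiv m_3\pmod{d_2}$ show that each of the pairs $(m_1,m_2)$ and $(m_3,m_4)$ determines the other. By the Cauchy--Schwarz inequality the mass is at most $1$.

Finally, exchanging $m_3$ and $m_4$ exchanges $B$ and $C$, and corresponds to an isometry of $L^2(X^4)$. So we may assume $d_2\le d_1$, and we are left with the case
\begin{equation}\label{small}
d_2\le N^{1/2},\qquad d_3\le N.
\end{equation}

\subsection{Counting proportional quadruples}
For $\m\in\cQ$, let $\rho(\m)$ be the number of $\m'\in\cQ$ that lie in the same class as $\m$ modulo $q'$ and have $|C'|\le|C|$. Here $A',B',C'$ are the integers attached to $\m'$.

\begin{lemma}\label{multiplicity}
Assume \eqref{conditions} and \eqref{small}. For fixed $m_1$ and $m_4$, the sum of $\rho(\m)$ over the $\m\in\cQ$ with these two entries is $O(c^\ep NY)$.
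\end{lemma}

\begin{proof}
Write $B=d_1x$, $C=d_2y$ and $\gamma=(x,y)$, and similarly $B'=d_1x'$, $C'=d_2y'$. If $\m'$ is counted by $\rho(\m)$, then
\[
(A',B',C')\equiv\lambda(A,B,C)\pmod{q'}
\]
for some unit $\lambda$. The integer $xy'-x'y$ is then divisible by the coprime numbers $q'$ and $\gamma$, and is at most $2N^2/(d_1d_2)$ in absolute value. So it takes $O(1+d_3N^2/(q\gamma))$ values.

Each value determines $y'$ modulo $|y|/\gamma$. As $|y'|\le|y|$, this leaves $O(\gamma)$ choices of $y'$, and $x'$ is then determined. Now $\lambda\equiv C'/C$ is known modulo $q'$, and so $A'$ is known modulo $q'd_3=q/(d_1d_2)$. Since $A'$ lies in an interval of length at most $2N$, we obtain
\[
\rho(\m)\ll\left(\gamma+\frac{d_3N^2}q\right)\left(1+\frac{Nd_1d_2}q\right).
\]

When $m_1$ and $m_4$ are fixed, so is $y$, and $\m$ is determined by $B$. We have
\[
\sum_{0<|x|\le N/d_1}(x,y)\ll c^\ep\frac N{d_1}.
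\]
Also $A=m_1+m_4-B$, so $B$ lies in one residue class modulo $d_1d_3$ and takes $O(1+N/(d_1d_3))$ values. The sum in the lemma is therefore
\[
\ll c^\ep Y\left(\frac N{d_1}+d_3\right)\left(1+\frac{Nd_1d_2}q\right)
=c^\ep Y\left(\frac N{d_1}+d_3+\frac{N^2d_2}q+\frac{Nd_1d_2d_3}q\right).
\]
By \eqref{small} and the hypothesis $N^{3/2}\le q$, each term in the last bracket is at most $N$.
\end{proof}

\subsection{End of the proof}
Every $\m\in\cQ$ is generic modulo $q'$. Let $\cC$ run over the intersections of $\cQ$ with the classes modulo $q'$. Write $k_c=k_{q'}\otimes k_{c/q'}$, and apply Proposition \ref{restriction} to the first factor and Proposition \ref{size} to the second. This gives
\begin{equation}\label{afterrestriction}
\|\Xi_\cQ\|\ll c^{1/2+\ep}\Bigl(\sum_\cC\Bigl(\sum_{\m\in\cC}|\omega_\m|\Bigr)^{4/3}\Bigr)^{3/4}.
\end{equation}
If the elements of $\cC$ are listed by increasing $|C|$, the $j$-th has $\rho(\m)\ge j$. Hence $\sum_{\m\in\cC}1/\rho(\m)\ll c^\ep$, and H\"older's inequality yields
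\[
\sum_\cC\Bigl(\sum_{\m\in\cC}|\omega_\m|\Bigr)^{4/3}\ll c^\ep\sum_{\m\in\cQ}\rho(\m)^{1/3}|\omega_\m|^{4/3}.
\]
By H\"older's inequality again, the last sum is at most
\[
\Bigl(\sum_{\m\in\cQ}\rho(\m)|\alpha_{m_1}\alpha_{m_4}|^2\Bigr)^{1/3}
\Bigl(\sum_{\m\in\cQ}|\alpha_{m_1}\alpha_{m_4}|\,|\alpha_{m_2}\alpha_{m_3}|^2\Bigr)^{2/3}.
\]
The first of these two sums is $O(c^\ep NY)$ by Lemma \ref{multiplicity}. In the second, fixing $m_2$ and $m_3$ fixes $m_1-m_4$, and the sum of $|\alpha_{m_1}\alpha_{m_4}|$ is then at most $1$. So the second sum is at most $1$. Substituting in \eqref{afterrestriction}, we get $\|\Xi_\cQ\|\ll c^{1/2+\ep}(NY)^{1/4}$. This proves \eqref{goal}, and with it Theorem \ref{fourth}. \qed

\section{Singular vectors and words: Proof of Theorem \ref{main2}}\label{sec:words}

Put $H=\lceil c/N\rceil$, so that $H\le c$. The $N$ blocks $\{jH,\dots,jH+H-1\}$, $0\le j<N$, cover the integers in $[0,c)$ and are contained in $[0,2c)$.

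\subsection{The projections}
The first lemma allows us to treat $P_I$ as an average of translations over a single block.

\begin{lemma}\label{blocks}
If $I$ has length at most $N$, then
\[
H\sum_K\max_{h\in K}|\nu_I(h)|\ll c^\ep,
\]
where $K$ runs over the blocks.
\end{lemma}

\begin{proof}
By M\"obius inversion,
\[
|\nu_I(h)|\le\sum_{d\mid c}\frac1c\Bigl|\sum_{m\in I,\ d\mid m}e_c(mh)\Bigr|.
\]
A term with $d>N$ is at most $1/c$, and contributes at most $HN/c\le2$. A term with $d\le N$ is a geometric sum, and is $O(\kappa_d(h))$, where
\[
\kappa_d(h)=\frac1c\Bigl(\frac dN+\operatorname{dist}\Bigl(\frac{hd}c,\Z\Bigr)\Bigr)^{-1}.
\]
On a block, $hd/c$ varies by at most $d/N$, so $\kappa_d$ varies by a factor at most $2$. The contribution of $d$ is therefore
\[
\ll\sum_{0\le h<2c}\kappa_d(h)\ll\frac dc\Bigl(\frac Nd+\frac cd\log2c\Bigr)\ll\log2c.
\]
Summing over the divisors $d$ finishes the proof.
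\end{proof}

\subsection{Coincidences among words}
The next lemma is a form of a well-known estimate; compare \cite{ACZ}.

\begin{lemma}\label{energy}
Let $K,K'$ be intervals of length $H$. The congruence $hk\equiv h'k'\pmod c$ has $O(c^\ep H^2(1+H^2/c))$ solutions with $h,h'\in K$ and $k,k'\in K'$.
\end{lemma}

\begin{proof}
Fix $i=h-h'$ and $j=k-k'$. The case $i=j=0$ gives $H^2$ solutions. In the other cases the congruence reads $h'j+k'i\equiv-ij\pmod c$. The integer $h'j+k'i$ lies in an interval of length $O(H^2)$, so it has $O(1+H^2/c)$ possible values. Each value is taken by $O(H(i,j)/\max(|i|,|j|))$ pairs $(h',k')$. Finally, the sum of $(i,j)/\max(|i|,|j|)$ over the non-zero pairs with $|i|,|j|<H$ is $O(H\log2H)$.
\end{proof}

For $\mathbf h=(h_1,h_2,h_3,h_4)$ define the matrix
\[
W(\mathbf h)=T^{h_1}wT^{h_2}wT^{h_3}wT^{h_4}.
\]

\begin{lemma}\label{words}
Let $K_1,\dots,K_4$ be intervals of length $H$. For any function $f$ on $G$,
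\[
\Bigl(\frac1{H^4}\sum_{\mathbf h\in K_1\times\dots\times K_4}|f(W(\mathbf h))|\Bigr)^4
\ll\frac{c^\ep}{H^4}\left(1+\frac{H^2}c\right)\sum_{g\in G}|f(g)|^4 .
\]
\end{lemma}

\begin{proof}
With $D=a+h_2h_3$, multiplication gives
\[
W(\mathbf h)=\begin{pmatrix}ah_3+h_1D&*\\D&ah_2+h_4D\end{pmatrix},\qquad\det W(\mathbf h)=-a^3 .
\]
Let $\Omega$ be the set of matrices over $R$ with determinant $-a^3$. The equation $\lambda^2=1$ has $O(c^\ep)$ solutions in $R$, so the map $\Omega\to G$ has fibres of size $O(c^\ep)$. For $d\mid c$ and $g\in\Omega$ put
\[
\mu_d(g)=H^{-4}\,\#\{\mathbf h\in K_1\times\dots\times K_4:\ W(\mathbf h)=g,\ (D,c)=d\}.
\]
By H\"older's inequality,
\begin{equation}\label{holder}
\Bigl(\sum_{g\in\Omega}\mu_d(g)|f(g)|\Bigr)^4\ll c^\ep\|\mu_d\|_1^2\|\mu_d\|_2^2\sum_{g\in G}|f(g)|^4 .
\end{equation}

If $d\mid D$, then $h_2$ is a unit modulo $d$ and determines $h_3$ modulo $d$. Hence $\|\mu_d\|_1\le1/d+1/H$.

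To bound $\|\mu_d\|_2$, suppose that $W(\mathbf h)=W(\mathbf h')$. The lower left entries give $h_2h_3\equiv h_2'h_3'\pmod c$, and Lemma \ref{energy} bounds the number of choices for these four variables. There are $H^2$ choices for $h_1'$ and $h_4'$. The upper left entry then determines $h_1$ modulo $c/d$. Once $h_1$ is chosen, the equation determines $T^{h_4}$, and hence $h_4$. Therefore
\[
\|\mu_d\|_2^2\ll\frac{c^\ep}{H^4}\left(1+\frac{H^2}c\right)\left(1+\frac{Hd}c\right).
\]
As $d,H\le c$, we have $(1/d+1/H)(1+Hd/c)\le4$. We insert these bounds and $\|\mu_d\|_1\le1$ in \eqref{holder}, take fourth roots and sum over $d$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
In view of \eqref{operator}, and since $-J$ is again an interval, it suffices to bound $\eta=\|P_JwP_I\|$. We may assume that $\eta>0$. As $w$ is self-adjoint, the singular value decomposition provides unit vectors $u\in V(I)$ and $v\in V(J)$ with
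\[
P_Jwu=\eta v,\qquad P_Iwv=\eta u .
\]
Put $f(g)=\la gu,v\ra$. By Lemma \ref{projection},
\[
\eta^3=\la P_JwP_IwP_JwP_Iu,v\ra
=\sum_{\mathbf h\in R^4}\nu_J(h_1)\nu_I(h_2)\nu_J(h_3)\nu_I(h_4)f(W(\mathbf h)).
\]
By Lemma \ref{blocks}, there are blocks $K_1,\dots,K_4$ such that
\[
\eta^3\ll\frac{c^\ep}{H^4}\sum_{\mathbf h\in K_1\times\dots\times K_4}|f(W(\mathbf h))|.
\]
We apply Lemma \ref{words} and Theorem \ref{fourth}. Since $H\asymp c/N$, the result is
\[
\eta^{12}\ll c^\ep\,\frac{N^4}{c^4}\left(1+\frac c{N^2}\right)\cdot cN^{1/2}\left(1+\frac{N^2}q\right)^{1/2}.
\]
Taking twelfth roots and multiplying by $c$ gives the first bound of the theorem. If $r\le c^{1/4}$, then $\sqrt c\le q^{2/3}$, and the choice $N=\lfloor\sqrt c\rfloor$ gives \eqref{nearsqfree}. \qed

\section{Squarefree and general moduli: Proof of Theorem \ref{main}}\label{sec:moduli}

Throughout this section we assume that $\|\alpha\|,\|\beta\|\le1$.

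\subsection{Removing common factors}
Split $\cB$ into $O(c^\ep)$ pieces according to the coprime integers $(m,c)$ and $(n,c)$, and let $d$ be their product. If a prime $p$ divides exactly one of two integers $x,y$, then $S(x,y;p)=-1$ and $S(x,y;p^j)=0$ for $j\ge2$. By twisted multiplicativity, a piece vanishes unless $d$ is squarefree and coprime to $\ell=c/d$. In that case
\[
S(am,n;c)=\mu(d)\,S(a\bar d^{\,2}m,n;\ell),\qquad(mn,\ell)=1,
\]
where $\mu$ is the M\"obius function. So it is enough to bound forms of the type $\cB^*$, on the same intervals, to a modulus $\ell\mid c$. We denote such a form by $\cB^*_\ell$.

\subsection{Proof of part (1)}
If $N\le\ell^{2/3}$, Theorem \ref{main2} with $q=\ell$ gives
\[
\cB^*_\ell\ll\ell^\ep\bigl(\ell^{5/6}N^{5/24}+\ell^{17/24}N^{11/24}\bigr);
\]
the two terms come from the cases $N^2\le\ell$ and $N^2\ge\ell$. If $N>\ell^{2/3}$, we use $\cB^*_\ell\ll(\ell+N)\ell^\ep$ from \eqref{trivial}, together with
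\[
\ell\le\ell^{17/24}N^{11/24},\qquad N\le c^{5/6}N^{5/24}.
\]
Since $\ell\le c$, the bound \eqref{sqfree} follows in both cases. \qed

\subsection{Two bounds for factorable moduli}
For part (2) we quote the following results. The first refines a theorem of Blomer and Mili\'cevi\'c \cite{BM}.

\begin{theorem}[{Mili\'cevi\'c, Qin and Wu \cite[Theorem 2.1]{MQW}}]\label{mqw}
Let $s\mid\ell$ and $(a,\ell)=1$. If $\alpha$ and $\beta$ are supported on $[M_1,2M_1]$ and $[M_2,2M_2]$, with $M_1,M_2\ge1$, then
\begin{multline*}
\sum_{m,n}\alpha_m\beta_nS(amn,1;\ell)\ll\|\alpha\|\|\beta\|\,\ell^{1/2+\ep}(M_1M_2)^{1/2}\\
\times\left(M_1^{-1/2}s^{1/2}+\ell^{-1/4}s^{1/4}+M_2^{-1/2}\ell^{1/4}s^{-1/4}\right).
\end{multline*}
\end{theorem}

\begin{theorem}[{Pascadi \cite[Theorem 1.2]{Pa}}]\label{pascadi}
Let $\ell=dd'e$ with $d'\mid d$ and $(d,e)=1$, and let $f$ be the largest integer with $f^2\mid\ell d$. If $I,J$ have length at most $\sqrt\ell$, then the form $\cB$ to the modulus $\ell$ is
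\[
\ll\|\alpha\|\|\beta\|\,\ell^{1+\ep}\left(\frac f{\min(\ell,d^2)}\right)^{1/6}.
\]
\end{theorem}

\subsection{Proof of part (2)}
If $\ell\le c^{19/20}$, the second bound in \eqref{trivial} suffices. For the remaining $\ell$ we shall prove
\begin{equation}\label{lastgoal}
\cB^*_\ell\ll c^{1/2+\ep}\ell^{9/20},
\end{equation}
which is enough because $\ell\le c$.

The integers in $[1,\sqrt c]$ can be cut into $O((c/\ell)^{1/2})$ intervals of length at most $\sqrt\ell$. By the Cauchy--Schwarz inequality, \eqref{lastgoal} therefore follows from the bound $\|\alpha\|\|\beta\|\ell^{19/20+\ep}$ for intervals of that length. Write $\ell=qr$, where $q$ is squarefree, $r$ is squarefull and $(q,r)=1$. There are three cases.

\smallskip
\noindent\emph{Case 1: $r\le\ell^{1/5}$.} We use \eqref{nearsqfree}, noting that $\frac{15}{16}+\frac1{120}<\frac{19}{20}$.

\smallskip
\noindent\emph{Case 2: $\ell$ has a divisor $s\in[\ell^{1/5},\ell^{2/5}]$.} For $(n,\ell)=1$ we have $S(am,n;\ell)=S(amn,1;\ell)$. Split $m$ and $n$ into dyadic ranges and apply Theorem \ref{mqw}. Its bound increases with $M_1$ and $M_2$, which are at most $\sqrt c$. Using also $c^{-1/4}\le\ell^{-1/4}$, we find
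\[
\cB^*_\ell\ll c^{1/2+\ep}\ell^{1/2}\left(\ell^{-1/4}s^{1/2}+\ell^{-1/4}s^{1/4}+s^{-1/4}\right).
\]
Each term in the bracket is at most $\ell^{-1/20}$, which gives \eqref{lastgoal} directly.

\smallskip
\noindent\emph{Case 3: neither of the above holds.} Let $s$ be the largest divisor of $\ell$ composed of primes below $\ell^{1/5}$. Then $s<\ell^{1/5}$, since otherwise multiplying its prime factors one at a time would produce a divisor as in Case 2. All other prime factors of $\ell$ exceed $\ell^{2/5}$, so there are at most two of them, counted with multiplicity. As $r>\ell^{1/5}>s$, the number $\ell/s$ is not squarefree. Hence $\ell=p^2s$ with a prime $p>\ell^{2/5}$.

We apply Theorem \ref{pascadi}, to sequences supported on integers coprime to $\ell$, with $d=ps$, $d'=p$ and $e=1$. Then $f=ps$ and $d^2\ge\ell$, so the saving is $p^{-1/6}\le\ell^{-1/15}$.

\smallskip
This proves \eqref{lastgoal} and completes the proof of Theorem \ref{main}. \qed

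\section{Points on modular hyperbolas: Proof of Corollary \ref{hyperbola}}\label{sec:hyp}

Let $F_i(z)$ be the number of representations $z=x+h$ in $\F_p$ with $x\in E_i$ and $1\le h\le H$. Put $\widehat F_i(m)=\sum_zF_i(z)e_p(-mz)$. By Fourier inversion, the number of solutions is
\[
\sum_{z\ne0}F_1(z)F_2(a/z)=\frac1{p^2}\sum_{-p/2<m,n\le p/2}\widehat F_1(m)\widehat F_2(n)S(am,n;p).
\]
The term $m=n=0$ equals $(p-1)|E_1||E_2|H^2/p^2$. This differs from the stated main term by at most $(|E_1||E_2|)^{1/2}H^2/p$.

Since $H\ge\sqrt p$, summing a geometric series gives
\[
\widehat F_i(m)\ll\frac H{1+|m|/\sqrt p}\,\bigl|\widehat{1_{E_i}}(m)\bigr|.
\]
Cut $(-p/2,p/2]$ into intervals of length $\lfloor\sqrt p\rfloor$, one of them possibly shorter. By the Cauchy--Schwarz inequality and Parseval's identity, the $\ell^2$ norms of $\widehat F_i$ on these intervals add up to $O(H(p|E_i|)^{1/2})$. We apply part (1) of Theorem \ref{main} to each pair of intervals. The terms other than $m=n=0$ then contribute
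\[
\ll p^{-2}\cdot p^{15/16+\ep}\cdot H^2p\,(|E_1||E_2|)^{1/2},
\]
which is the stated error term. \qed

\begin{thebibliography}{BFKMM}

\bibitem[ACZ]{ACZ} A. Ayyad, T. Cochrane and Z. Zheng, \emph{The congruence $x_1x_2\equiv x_3x_4\pmod p$, the equation $x_1x_2=x_3x_4$, and mean values of character sums}, J. Number Theory \textbf{59} (1996), 398--413.

\bibitem[BFKMM]{BFKMM} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel and D. Mili\'cevi\'c, \emph{On moments of twisted $L$-functions}, Amer. J. Math. \textbf{139} (2017), 707--768.

\bibitem[BM]{BM} V. Blomer and D. Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. \textbf{25} (2015), 453--516.

\bibitem[BP]{BP} V. Blomer and A. Pascadi, \emph{Bilinear forms with Kloosterman sums via quadratic characters}, arXiv:2607.24311.

\bibitem[KMS1]{KMS1} E. Kowalski, Ph. Michel and W. Sawin, \emph{Bilinear forms with Kloosterman sums and applications}, Ann. of Math. (2) \textbf{186} (2017), 413--500.

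\bibitem[KMS2]{KMS2} E. Kowalski, Ph. Michel and W. Sawin, \emph{Stratification and averaging for exponential sums: bilinear forms with generalized Kloosterman sums}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{21} (2020), 1453--1530.

\bibitem[MQW]{MQW} D. Mili\'cevi\'c, X. Qin and X. Wu, \emph{Bilinear forms with Kloosterman sums and moments of twisted $L$-functions}, arXiv:2511.07550.

\bibitem[MT]{MT} G. Mockenhaupt and T. Tao, \emph{Restriction and Kakeya phenomena for finite fields}, Duke Math. J. \textbf{121} (2004), 35--74.

\bibitem[Pa]{Pa} A. Pascadi, \emph{Non-abelian amplification and bilinear forms with Kloosterman sums}, arXiv:2511.08445.

\bibitem[Sh]{Sh} I. D. Shkredov, \emph{Modular hyperbolas and bilinear forms of Kloosterman sums}, J. Number Theory \textbf{220} (2021), 182--211.

\end{thebibliography}

\end{document}
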